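\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\tM}{\widetilde M}
\newcommand{\kcal}{\mathcal K}
\newcommand{\ical}{\mathcal I}
\newcommand{\tcal}{\mathcal T}
\newcommand{\ep}{\epsilon}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{maindefin}{{\sc Definition}}
\newtheorem{lem}{Lemma}[section]

\title[$L^1$ norms and restrictions to small sets]
{$L^1$ norms of eigenfunctions and restrictions to small sets: negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any compact surface of negative curvature, every $L^2$-normalized eigenfunction with eigenvalue $\lambda^2$ has $L^1$ norm at least $c_\ep\lambda^{-1/12-\ep}$. In constant curvature the bound is $c_\ep\lambda^{-1/20-\ep}$. The universal bound $c\lambda^{-1/4}$ of Sogge and Zelditch had been improved on such surfaces only by logarithms, except in arithmetic cases. We also bound the mass of the restriction of an eigenfunction to an arbitrary set of small area. The main step is a large sieve inequality for beams which have been propagated to their local Ehrenfest time.
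\end{abstract}

\maketitle

This article concerns the restriction of eigenfunctions to small sets. Let $(M,g)$ be a compact connected smooth surface without boundary, and let
$$-\Delta\phi=\lambda^2\phi,\qquad \|\phi\|_{L^2(M)}=1,\qquad \lambda\geq 2 .$$
The quantum ergodic restriction theorem of Toth and Zelditch \cite{TZ} says that, when the geodesic flow is ergodic, almost all eigenfunctions have the expected $L^2$ mass on any fixed asymmetric curve. Like quantum ergodicity itself, it allows $|\phi|^2$ to be carried by a set of very small measure which changes with $\phi$. The random wave model predicts that this does not happen in negative curvature, and in particular that $\|\phi\|_{L^1}\geq c>0$. The same gap between $L^2$ and $L^1$ information, on curves, is a main obstacle in counting nodal intersections and nodal domains \cite{GRS,JZ}.

On every compact surface one has the bound of Sogge and Zelditch \cite{SoZ},
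\begin{equation}\label{SZ}
\|\phi\|_{L^1(M)}\geq c\,\lambda^{-1/4}.
\end{equation}
It is attained by highest weight spherical harmonics, which live on a tube of area $\lambda^{-1/2}$. Our main result improves \eqref{SZ} by a power for all eigenfunctions of all negatively curved surfaces. The exponent does not depend on the pinching. We write $|E|$ for the area of $E$.

\begin{maintheo}\label{main}
Let $(M,g)$ have negative curvature and let $\ep>0$. There is $c=c(M,g,\ep)>0$ such that every eigenfunction satisfies
$$\|\phi\|_{L^1(M)}\geq c\,\lambda^{-\frac1{12}-\ep}.$$
Moreover, for $\lambda$ large and every Borel set $E$ with $|E|\leq\lambda^{-\frac16-\ep}$,
$$\int_{M\setminus E}|\phi|^2\geq(\log\lambda)^{-C},\qquad C=C(M,g).$$
\end{maintheo}

On hyperbolic surfaces the exponent is better and there is no logarithmic loss. No arithmetic structure is assumed.

\begin{maintheo}\label{hyp}
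Let $(M,g)$ have constant negative curvature and let $\ep>0$. There is $c=c(M,g,\ep)>0$ such that every eigenfunction satisfies
$$\|\phi\|_{L^1(M)}\geq c\,\lambda^{-\frac1{20}-\ep}.$$
Moreover, as $\lambda\to\infty$, uniformly in the Borel set $E$,
$$\int_E|\phi|^2\leq\begin{cases}1-c,& |E|\leq\lambda^{-\frac1{10}-\ep},\\[2pt] \frac12+o(1),& |E|\leq\lambda^{-\frac16-\ep}.\end{cases}$$
\end{maintheo}

\subsection{Restrictions to curves}
Let $Z_\phi$ be the nodal set of $\phi$. Fix a point of the universal cover $\tM$, and let $C_t$ be the distance circle of radius $t$ around it, regarded as an immersed curve in $M$.

\begin{maincor}
Let $\alpha=\frac1{12}$, or $\alpha=\frac1{20}$ in constant curvature. Then
$$\int_{Z_\phi}|\nabla\phi|\,dS\geq c\,\lambda^{2-\alpha-\ep},\qquad
\int_0^{\operatorname{diam}M}\|\phi\|_{L^1(C_t)}\,dt\geq c\,\lambda^{-\alpha-\ep}.$$
\end{maincor}

The first bound follows from the identity $\lambda^2\|\phi\|_{L^1}=2\int_{Z_\phi}|\nabla\phi|\,dS$ of \cite{SoZ}. The second follows by integrating in polar coordinates.

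\subsection{Outline of the proof of Theorems \ref{main} and \ref{hyp}}
In \S\ref{beams} we write $\phi$ as a superposition of wave packets, each concentrated along a short geodesic segment. The squares of the coefficients define a measure $\mu$ on the set of packets, of total mass $1+o(1)$. A set $B$ of packets defines a part $\phi_B$ of $\phi$, with
$$\langle\phi_B,\phi\rangle=\mu(B),\qquad \|\phi_B\|_{L^2}^2\leq\mu(B).$$
An {\it $r$-beam} is a sum of packets whose geodesics lie in a square of side $r$ in the space of geodesics. Given $K\geq1$, such a square is {\it heavy} if its mass exceeds $Kr$. We let $L$ be the set of {\it light} packets, those lying in no heavy square. Precise definitions, which involve a small parameter $\ep$, are in \S\ref{heavy}.

\begin{mainprop}\label{light}
For every $K\geq1$, \ $\|\phi_L\|_{L^4}^4\leq C\lambda^{7\ep}K$.
\end{mainprop}

By H\"older's inequality, it then suffices to bound $\mu(L)$ from below. We do this by showing that heavy beams cannot remain heavy under propagation.

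Write $M=\Gamma\backslash\tM$, and let $d$ be the distance on $\tM$. For $z,w\in\tM$, let $J(z,w)$ be the length at $w$ of the normal Jacobi field along $[z,w]$ which vanishes at $z$ with unit derivative. It is symmetric in $z,w$, and equals $\sinh d$ in curvature $-1$. The local Ehrenfest time is the distance at which $J=\lambda$. We call a $\lambda$-dependent function {\it tame} if it and each of its derivatives are bounded by some power of $\log\lambda$.

\begin{maindefin}\label{ehr}
Let $\lambda\leq N\leq\lambda^{1+\ep}$. An {\em Ehrenfest operator of level $N$} is an operator $\kcal$ on $M$ with kernel
$$\sum_{\gamma\in\Gamma}e^{\pm i\lambda d(z,\gamma w)}A(z,\gamma w)+O(\lambda^{-10}),$$
where the sign is fixed and $A$ is tame, invariant under the diagonal action of $\Gamma$, and supported where $J\asymp N$.
\end{maindefin}

\begin{mainprop}\label{sieve}
Let $\kcal$ be an Ehrenfest operator of level $N$. Then
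$$\|\kcal\|_{L^2\to L^2}\leq \frac N\lambda(\log\lambda)^C.$$
If $f,f'$ are $r$-beams with coefficient vectors $b,b'$, then
$$|\langle\kcal f',f\rangle|\leq r\,\frac N\lambda\,(\log\lambda)^C\,\|b\|_{\ell^2}\|b'\|_{\ell^2}.$$
\end{mainprop}

Green's formula provides an Ehrenfest operator of level $\lambda$ which reproduces $\phi$. There are at most $C/(Kr)$ heavy squares of side $r$, so the factor $r$ is just what is needed to sum over heavy beams of equal width. Beams of widths $r\leq r'$ cost an extra factor $(r'/r)^{1/2}$. This leads to $K\approx\lambda^{1/6}$ and to Theorem \ref{main}.

In constant curvature we split the heavy beams into wide and narrow ones, and take $K\approx\lambda^{1/10}$. If the light part were small, the wave group would exchange the two classes at time $\log\lambda$, and also at time $(1+\frac1k)\log\lambda$. The group law forbids this, and Theorem \ref{hyp} follows.

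\subsection{Comparison to earlier results}
The bound \eqref{SZ} follows from Sogge's $L^p$ upper bounds \cite{So} by H\"older's inequality. Its improvements in negative curvature come from improved $L^p$ and Kakeya--Nikodym bounds, and to our knowledge they are all logarithmic; see Blair--Sogge \cite{BS2} and Huang--Sogge \cite{HS}. Power savings are known for Hecke--Maass forms, by arithmetic amplification \cite{Ma,HH}. We do not improve any $L^p$ upper bound for $\phi$. A lower bound in $L^1$ only requires that some substantial part of $\phi$ be small in $L^4$.

Proposition \ref{light} is a wave packet form of the microlocal Kakeya--Nikodym inequality of Blair and Sogge \cite{BS1}. It rests on the arguments of Carleson--Sj\"olin, H\"ormander and C\'ordoba \cite{CS,Ho1,Co}, and we include the proof for completeness.

Proposition \ref{sieve} is a relative of the dispersive estimates behind the entropy bounds of Anantharaman and Nonnenmacher \cite{An,AN}. Stopping each geodesic at its own Ehrenfest time is an idea of Rivi\`ere \cite{Ri}. The way in which orthogonality at the Ehrenfest time gives the constant $\frac12$ goes back to Faure and Nonnenmacher \cite{FN}, for quantum cat maps. The control theorems of \cite{DJ,DJN} bound the mass on a fixed open set from below. They do not apply to $M\setminus E$, which may depend on $\phi$ and have empty interior.

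\subsection{Further problems}
We fall short of the conjectured bound $\|\phi\|_{L^1}\geq c$, and even of $c_\ep\lambda^{-\ep}$. The exponents $\frac1{12}$ and $\frac1{20}$ come entirely from the interaction of beams of different widths. Our results also give no $L^1$ bound on a prescribed curve. Proposition \ref{light} is special to dimension two.

\subsection{Organization and conventions}
In \S\ref{geometry} we collect estimates for long geodesics, and in \S\ref{beams} we construct the packets. Propositions \ref{light} and \ref{sieve} are proved in \S\ref{L4} and \S\ref{LS}, and the theorems in \S\ref{proof1} and \S\ref{proof2}. The Appendix derives the two Ehrenfest operators we use from the Hadamard parametrix.

Throughout, $h=\lambda^{-1}$, the number $\ep>0$ is small and fixed, and $\lambda$ is large. Bounded $\lambda$ are covered by \eqref{SZ}. {\it Negligible} means $O(h^\infty)$. We prove the theorems with a fixed multiple of $\ep$ in place of $\ep$.

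\section{Geometry of long geodesics}\label{geometry}

Since $M$ is compact, the curvature $\kappa$ of $\tM$ lies between two negative constants and has bounded derivatives. All derivatives below are covariant.

\begin{lem}\label{jacobi}
The derivatives of $\log(J/d)$ of each order are $O((1+d)^C)$ on $\tM\times\tM$. On $\{d\geq1\}$ we have:
\begin{enumerate}
\item[(a)] $|\nabla\log J|\leq C$, and the radial derivative of $\log J$ in either variable is at least $c>0$.
\item[(b)] $J(z,w)\asymp J(z,p)J(p,w)$ if $p\in[z,w]$ is at distance at least $1$ from both ends.
\item[(c)] The derivatives of $d$ of each order are $O(d^C)$, and those involving both variables are $O(d^C/J)$. Also $|\nabla_z\nabla_wd|=1/J$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x(t)$, $0\leq t\leq1$, be the geodesic from $z$ to $w$. A derivative $Y$ of $x(t)$ with respect to the endpoints solves an inhomogeneous Jacobi equation with bounded boundary values. Its right side $F$ is a polynomial, with bounded coefficients, in $\dot x$, the derivatives of lower order, and their first $t$-derivatives. Since $\kappa<0$, we have $|Y|''\geq-|F|$ in the sense of distributions. This bounds $Y$, and the equation then bounds $Y''$ and $Y'$. By induction,
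\begin{equation}\label{geodder}
\text{the derivatives of $x(t)$ and of $d^2$ in $(z,w)$ of each order are }O((1+d)^C).
\end{equation}

Put $q(t)=-d^2\kappa(x(t))\geq0$. Then $J/d=y(1)$, where $y''=qy$, $y(0)=0$, $y'(0)=1$. Let $G$ be the Dirichlet Green kernel of $-\partial_t^2+q$ on $[0,1]$, so that $0\leq G\leq1$. Under a variation of $q$,
$$\delta\log y(1)=\int_0^1G(t,t)\,\delta q(t)\,dt,\qquad \delta G=-G\,\delta q\,G.$$
Together with \eqref{geodder}, these formulas give the first assertion.

Let $d\geq1$, and move $z$ at unit speed normally to the geodesic. Then $|\delta q(t)|\leq Cd^2e^{-cdt}$, while $G(t,t)\leq C/d$ because $q\geq cd^2$. Hence $\delta\log J=O(1)$. The radial derivative of $\log J$ is $\asymp1$ by Riccati comparison. This proves (a).

For (b), consider the logarithmic derivatives of the Jacobi fields vanishing at $z$ and at $p$. They are positive solutions of the same Riccati equation, so beyond distance $1$ from $p$ their difference decays exponentially. Integrating gives (b).

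Finally, $\nabla_z\nabla_wd=\pm J^{-1}n_z\otimes n_w$, where the unit normals $n_z,n_w$ are the rotations of $\nabla_zd,\nabla_wd$. Differentiating this identity gives (c).
\end{proof}

\begin{lem}\label{angles}
Let $N$ be large and $J(o,p)\asymp J(o,p')\asymp N$. Let $\theta$ be the angle between $p$ and $p'$ at $o$.
\begin{enumerate}
\item[(a)] $d(p,p')\leq C(1+N\theta)$.
\item[(b)] If $N\theta$ exceeds a large constant, then on the ball $B(o,1)$ the function $S=d(\cdot,p)-d(\cdot,p')$ satisfies $|\nabla S|\asymp\theta$. Its derivatives of each positive order are $O(\theta(\log N)^C)$.
\end{enumerate}
\end{lem}

\begin{proof}
In polar coordinates at $o$ the metric is $dt^2+J^2d\vartheta^2$. By Lemma \ref{jacobi}(a), the level set $\{J(o,\cdot)=N\}$ is a graph $t=t(\vartheta)$ with $t'=O(N)$, and $p,p'$ are at bounded radial distance from it. So $p$ and $p'$ are joined by a path of length $O(1+N\theta)$ along which $J(o,\cdot)\asymp N$. This gives (a).

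For $z\in B(o,1)$ we also have $J(z,\cdot)\asymp N$ and $d(z,\cdot)=O(\log N)$ along this path. Integrating Lemma \ref{jacobi}(c) along it gives the derivative bounds, and $|\nabla S(z)|\leq C(\theta+N^{-1})$. Now $|\nabla S(z)|$ is comparable to the angle between $p$ and $p'$ at $z$. Exchanging $z$ and $o$ gives $\theta\leq C(|\nabla S(z)|+N^{-1})$, which is the lower bound.
\end{proof}

\section{Decomposition into beams}\label{beams}

\subsection{Wave packets}
Let $\Lambda=\sqrt{-\Delta}$. Fix $\delta>0$, small compared with $1$ and with the injectivity radius. Choose $\rho$ with $\rho(0)=1$ and $0\leq\hat\rho\in C_0^\infty(\delta,2\delta)$, and put $\Pi=\rho(\lambda-\Lambda)$. Then
$$\|\Pi\|\leq1,\qquad \Pi\phi=\Pi^*\phi=\phi.$$
Up to a negligible error, $\Pi$ has kernel $h^{-1/2}e^{i\lambda d(z,y)}a(z,y)$, where $a$ is bounded in $C^\infty$ and supported where $d(z,y)\asymp\delta$ \cite[Lemma 5.1.3]{So}.

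Take a quadratic partition of unity subordinate to charts of diameter much smaller than $\delta$. In each chart, take a quadratic partition of unity near the unit covectors by semiclassical Fourier multipliers supported in narrow cones. Composing the two, inserting the density factor and cutting off again to the chart, we obtain finitely many operators $A_j:L^2(M)\to L^2(\R^2)$ with
$$\sum_jA_j^*A_j\leq I,\qquad \sum_jA_j^*A_j\phi=\phi+O(h^\infty).$$
The second relation holds because $\phi$ is microlocalized on $S^*M$.

By stationary phase, $\Pi A_j^*$ has kernel $h^{-1/2}e^{i\lambda d(z,y)}a_j(z,y)$ up to a negligible error. The amplitude is supported in a product $Z_j\times Y_j$, and the geodesics from $Y_j$ to $Z_j$ have length $\asymp\delta$ and nearly equal directions. We rotate the coordinates $y=(s,\xi)$ so that these geodesics are transverse to the lines $s=\text{const}$. Then
\begin{equation}\label{circle}
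\xi\mapsto\nabla_zd(z,(s,\xi))\ \text{ traverses an arc of the unit circle with speed}\asymp1.
\end{equation}
Define
$$T_{j,s}u(z)=h^{-1/2}\int e^{i\lambda d(z,(s,\xi))}a_j(z,s,\xi)\,u(\xi)\,d\xi.$$
By \eqref{circle}, the kernel of $T_{j,s}^*T_{j,s}$ is $O(\lambda(1+\lambda|\xi-\xi'|)^{-2})$. Hence
\begin{equation}\label{Tbound}
\|T_{j,s}\|_{L^2(\R)\to L^2(M)}\leq C.
\end{equation}

Choose a real $\eta\in C_0^\infty(-1,1)$ with $\sum_{m\in\Z}\eta(\cdot-m)^2=1$. For $\nu=(\xi_\nu,\sigma_\nu)\in\sqrt h\,\Z^2$, put
$$\omega_\nu(\xi)=(2\pi)^{-1/2}h^{-1/4}\,\eta\Big(\frac{\xi-\xi_\nu}{\sqrt h}\Big)e^{i\lambda\sigma_\nu\xi},\qquad \Psi_{j,s,\nu}=T_{j,s}\,\omega_\nu.$$
By Parseval's identity, $\sum_\nu|\langle u,\omega_\nu\rangle|^2=\|u\|_{L^2(\R)}^2$. Integration by parts in $\xi$ gives, for every $n$,
\begin{equation}\label{decay}
|\Psi_{j,s,\nu}(z)|\leq C_nh^{-1/4}\Big(1+h^{-1/2}\big|\partial_\xi d(z,(s,\xi_\nu))+\sigma_\nu\big|\Big)^{-n}.
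\end{equation}

Let $r_0$ be the dyadic number in $[h^{1/2-\ep},2h^{1/2-\ep})$. By \eqref{decay}, $\Psi_{j,s,\nu}$ is negligible outside a tube $\tcal_\nu$ of width $Cr_0$. Its axis is the geodesic segment leaving $(s,\xi_\nu)$ towards $Z_j$ with tangential momentum $\sigma_\nu$. The packets for which no such tube meets $Z_j$ have negligible sum, and we ignore them.

\subsection{Heavy squares}\label{heavy}
Let $\ical$ be the set of triples $(j,s,\nu)$, with Lebesgue measure in $s$ and counting measure in $j,\nu$. Define a contraction $W:L^2(M)\to L^2(\ical)$ by
$$Wu(j,s,\nu)=\langle A_ju(s,\cdot),\omega_\nu\rangle.$$
For measurable $B\subset\ical$, put
$$\mu(B)=\int_B|W\phi|^2,\qquad \phi_B=\Pi W^*\mathbf 1_BW\phi=\int_BW\phi(j,s,\nu)\,\Psi_{j,s,\nu}+O(h^\infty).$$
Then
\begin{equation}\label{parts}
\phi_\ical=\phi+O(h^\infty),\qquad\langle\phi_B,\phi\rangle=\mu(B),\qquad\|\phi_B\|_{L^2}^2\leq\mu(B)\leq1.
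\end{equation}
For $Q\subset\R^2$, let $\mu_{j,s}(Q)=\sum_{\nu\in Q}|W\phi(j,s,\nu)|^2$. Since $A_j\phi=A_j\Pi^*\phi$, we have $A_j\phi(s,\cdot)=T_{j,s}^*\phi+O(h^\infty)$. So \eqref{Tbound} gives
\begin{equation}\label{slice}
\mu_{j,s}(\R^2)\leq C.
\end{equation}

Fix $K\geq1$. A dyadic square $Q$ of side $r_Q\in[r_0,1]$ is {\it heavy} at $(j,s)$ if $\mu_{j,s}(Q)>Kr_Q$. By \eqref{slice}, a heavy square has
\begin{equation}\label{range}
\lambda^{-1/2}\leq r_Q\leq C/K.
\end{equation}
For each $(j,s)$, the maximal heavy squares are disjoint. The {\it light set} $L$ consists of the $(j,s,\nu)$ such that $\nu$ lies in no square which is heavy at $(j,s)$.

For $r_0\leq r\leq\lambda^{-\ep}$, an {\it $r$-beam} with coefficient vector $b$ is a function
$$f=\sum_{\nu\in Q}b_\nu\Psi_{j,s,\nu},$$
where $(j,s)$ is fixed and $Q$ is a square of side at most $r$. By \eqref{Tbound}, $\|f\|_{L^2}\leq C\|b\|_{\ell^2}$. By \eqref{decay}, $f$ is negligible outside the $Cr$-neighborhood of a geodesic segment $\ell$, its {\it axis}. We lift $f$ to a function supported in a small ball of $\tM$, and let $o$ be the midpoint of $\ell$.

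\begin{lem}\label{direction}
Let $f$ be an $r$-beam with $\|b\|_{\ell^2}=1$, let $A$ be tame, and let $2\leq d(o,p)\leq C\log\lambda$. Then $\int e^{\pm i\lambda d(z,p)}A(z)f(z)\,dz$ is negligible unless $[o,p]$ makes an angle $O(r)$ with one of the two directions of $\ell$.
\end{lem}

\begin{proof}
Insert a cutoff to the tube around $\ell$ whose derivatives of order $k$ are $O(r^{-k})$. The integral is then a superposition, of polynomially bounded total weight, of integrals in $z$ with phase $d(z,(s,\xi))\pm d(z,p)$. Here $(s,\xi)$ is within $Cr$ of the initial point of $\ell$.

On the support of the integrand, the gradient of the first term is within $Cr$ of the direction of $\ell$. If the angle in the statement exceeds a large multiple of $r$, the gradient of the whole phase is therefore at least $r$. The phase is tame by Lemma \ref{jacobi}. Integrating by parts $n$ times gains $(\lambda r^2)^{-n}\leq\lambda^{-2n\ep}$, up to logarithms.
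\end{proof}

\section{Analysis of $\phi_L$: Proof of Proposition \ref{light}}\label{L4}

By Minkowski's inequality it suffices to fix $(j,s)$ and to bound
$$\psi=\sum_\nu b_\nu\Psi_{j,s,\nu},\qquad b_\nu=(\mathbf 1_LW\phi)(j,s,\nu).$$
A dyadic square on which $b\not\equiv0$ is not heavy. With \eqref{slice}, this gives
\begin{equation}\label{frostman}
\sum_{|\nu'-\nu|\leq r}|b_{\nu'}|^2\leq CKr\qquad\text{for all $\nu$ and all }r\geq r_0.
\end{equation}
Write $\psi=\sum_m\psi_m$, where $\psi_m$ collects the terms with $\xi_\nu=m\sqrt h$.

\begin{lem}\label{square}
$\|\psi\|_{L^4}^4\leq Ch^{-2\ep}\int_M\big(\sum_m|\psi_m|^2\big)^2+O(h^\infty)$.
\end{lem}

\begin{proof}
Abbreviate $d(z,\xi)=d(z,(s,\xi))$. The integral $\int\psi_{m_1}\psi_{m_2}\bar\psi_{m_3}\bar\psi_{m_4}$ is a superposition of integrals in $z$ with uniformly smooth amplitudes and with phases
$$S(z)=d(z,\xi_1)+d(z,\xi_2)-d(z,\xi_3)-d(z,\xi_4),\qquad|\xi_i-m_i\sqrt h|\leq\sqrt h.$$
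By Whitney's theorem on even functions, $d(z,\xi_1)+d(z,\xi_2)$ is a smooth function of $z$, $u=\frac12(\xi_1+\xi_2)$ and $v=(\xi_1-\xi_2)^2$. It equals
$$2d(z,u)+\tfrac14v\,\partial_\xi^2d(z,u)+O(v^2).$$
By \eqref{circle}, the vectors $\nabla_z\partial_\xi d$ and $\nabla_z\partial_\xi^2d$ are uniformly linearly independent.

Define $(u',v')$ in the same way from $(\xi_3,\xi_4)$, and put $\varrho=|u-u'|+|v-v'|$. If the charts $Y_j$ are small enough, then $|\nabla S|\asymp\varrho$ and all derivatives of $S$ are $O(\varrho)$. So the integral is negligible unless $\varrho\leq h^{1-2\ep}$. In that case $(\xi_3,\xi_4)$ is within $Ch^{1/2-\ep}$ of $(\xi_1,\xi_2)$ or of $(\xi_2,\xi_1)$.

Thus each pair $(m_1,m_2)$ interacts with $O(h^{-2\ep})$ pairs $(m_3,m_4)$, and the Lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

For fixed $m$, a point lies in $O(h^{-\ep})$ of the tubes $\tcal_\nu$. Hence \eqref{decay} gives
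$$\sum_m|\psi_m|^2\leq Ch^{-1/2-\ep}\sum_\nu|b_\nu|^2\mathbf 1_{\tcal_\nu}+O(h^\infty).$$
If $\tcal_\nu$ and $\tcal_{\nu'}$ meet at an angle $\theta$, then $|\nu-\nu'|\leq C(\theta+r_0)$. Therefore
$$|\tcal_\nu\cap\tcal_{\nu'}|\leq\frac{Cr_0^2}{|\nu-\nu'|+r_0}.$$
Summing over dyadic values of $|\nu-\nu'|$ and using \eqref{frostman} and \eqref{slice}, we get
$$\int_M\Big(\sum_m|\psi_m|^2\Big)^2\leq Ch^{-4\ep}\sum_{\nu,\nu'}\frac{|b_\nu|^2|b_{\nu'}|^2}{|\nu-\nu'|+r_0}+O(h^\infty)\leq Ch^{-4\ep}K\log\lambda.$$
With Lemma \ref{square}, this proves Proposition \ref{light}.\qed

\section{Beams at the Ehrenfest time: Proof of Proposition \ref{sieve}}\label{LS}

Let $f,f'$ be $r$-beams with axes $\ell,\ell'$, midpoints $o,o'$ and unit coefficient vectors. Up to $O(\lambda^{-10})$,
\begin{equation}\label{gammasum}
\langle\kcal f',f\rangle=\sum_{\gamma\in\Gamma}\iint e^{\pm i\lambda d(z,\gamma w)}A(z,\gamma w)f'(w)\overline{f(z)}\,dw\,dz.
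\end{equation}
Only those $\gamma$ with $J(o,\gamma o')\asymp N$ occur, and there are polynomially many of them. By Lemma \ref{direction}, applied in each variable, we may restrict the sum to the set $\Gamma_r$ of those which also satisfy:
\begin{enumerate}
\item[(i)] $[o,\gamma o']$ makes an angle $O(r)$ with a direction of $\ell$;
\item[(ii)] $[o',\gamma^{-1}o]$ makes an angle $O(r)$ with a direction of $\ell'$.
\end{enumerate}
Here we used that moving the far endpoint by $O(1)$ changes the angle by $O(1/N)$.

The gain of $r$ comes from the next Lemma. It says that a restriction on the direction at one end forces the directions at the other end to be well separated.

\subsection{Separation of directions}

\begin{lem}\label{separation}
For any arc of directions at $o$ of length $1/(Nr)$, there are $O(1)$ elements $\gamma\in\Gamma_r$ for which $\gamma o'$ lies in a direction of that arc. The same holds for the points $\gamma^{-1}o$ seen from $o'$.
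\end{lem}

\begin{proof}
We may fix the direction of $\ell'$ in (ii). Let $p_0$ be the point on the ray from $o'$ in that direction with $J(o',p_0)=1/r$. Let $p_\gamma$ be the point of $[o',\gamma^{-1}o]$ with $J(o',p_\gamma)=1/r$. By (ii) and Lemma \ref{angles}(a), $d(p_0,p_\gamma)=O(1)$.

The point $\gamma p_\gamma$ lies on $[o,\gamma o']$, and $J(o,\gamma p_\gamma)\asymp Nr$ by Lemma \ref{jacobi}(b). Apply Lemma \ref{angles}(a) again, with $Nr$ in place of $N$. The points $\gamma p_\gamma$ belonging to one arc lie in a ball of bounded radius, and hence so do the points $\gamma p_0$. These belong to a single $\Gamma$-orbit. Since $M$ is compact, their number is bounded uniformly in $p_0$.

The second statement follows in the same way from (i).
\end{proof}

\subsection{The large sieve on a tube}

\begin{lem}\label{largesieve}
If $u$ is supported in the $Cr$-neighborhood of $\ell$, then
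$$\sum_{\gamma\in\Gamma_r}\Big|\int e^{\pm i\lambda d(z,\gamma o')}u(z)\,dz\Big|^2\leq r\,\frac N\lambda\,(\log\lambda)^C\|u\|_{L^2}^2.$$
\end{lem}

\begin{proof}
Choose $\chi\geq0$, equal to $1$ on the support of $u$ and supported on a set of area $O(r)$, whose derivatives of order $k$ are $O(r^{-k})$. By duality and Schur's test, it suffices to bound the row sums of the matrix
$$I_{\gamma\gamma'}=\int\chi(z)\,e^{i\lambda(d(z,\gamma o')-d(z,\gamma'o'))}\,dz.$$
Let $\theta$ be the angle between $\gamma o'$ and $\gamma'o'$ at $o$. If $\lambda r\theta$ is large, then so is $N\theta$, and Lemma \ref{angles}(b) lets us integrate by parts twice. Together with the trivial bound, this gives in all cases
$$|I_{\gamma\gamma'}|\leq r(\log\lambda)^C(1+\lambda r\theta)^{-2}.$$
By Lemma \ref{separation}, an arc of length $1/(\lambda r)$ accounts for $O(N/\lambda)$ elements $\gamma'$. Summing over such arcs proves the Lemma.
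\end{proof}

\subsection{Completion of the proof}
Write
$$d(z,\gamma w)=d(z,\gamma o')+d(w,\gamma^{-1}o)-d(o,\gamma o')+R_\gamma(z,w).$$
By Lemma \ref{jacobi}(c), $NR_\gamma$ is tame. Since $N\geq\lambda$, the function $e^{\pm i\lambda R_\gamma}A(z,\gamma w)$ is tame, uniformly in $\gamma$. Cut it off to coordinate boxes containing the supports of $f,f'$, and expand it in a Fourier series with characters $e_k(z)e_{k'}(w)$, $k,k'\in\Z^2$. The coefficients are at most $(\log\lambda)^C(1+|k|+|k'|)^{-5}$.

Up to a negligible error, \eqref{gammasum} is therefore bounded by $(\log\lambda)^C$ times
$$\sup_{k,k'}\sum_{\gamma\in\Gamma_r}\Big|\int e^{\pm i\lambda d(z,\gamma o')}e_k\bar f\,dz\Big|\;\Big|\int e^{\pm i\lambda d(w,\gamma^{-1}o)}e_{k'}f'\,dw\Big|.$$
We truncate $f,f'$ to their tubes, apply the Cauchy--Schwarz inequality in $\gamma$, and use Lemma \ref{largesieve} at both ends. This gives the estimate for beams.

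For the operator norm, split arbitrary functions into finitely many pieces supported in small balls. Repeat the argument with $r=1$, summing over all $\gamma$ with $J(o,\gamma o')\asymp N$. The conclusion of Lemma \ref{separation} then follows directly from Lemma \ref{angles}(a).\qed

\section{Proof of Theorem \ref{main}}\label{proof1}

We first sum Proposition \ref{sieve} over heavy squares.

\begin{lem}\label{heavysum}
Let $K\geq\lambda^{1/10}$. Let $B\subset\ical$ be the union, over all $(j,s)$, of the maximal heavy squares whose side lies in an interval with endpoints $r_-\leq r_+$. For every Ehrenfest operator $\kcal$,
$$|\langle\kcal\phi_B,\phi_B\rangle|\leq C\lambda^{2\ep}K^{-1}(r_+/r_-)^{1/2}.$$
\end{lem}

\begin{proof}
Let $Q,Q'$ be such squares at $(j,s)$ and $(j',s')$, with masses $m,m'$. By \eqref{range}, the corresponding parts $f,f'$ of $\phi_B$ are both $r$-beams with $r=\max(r_Q,r_{Q'})$. Heaviness gives $\sqrt m\leq m/\sqrt{Kr_Q}$, and likewise for $m'$. By Proposition \ref{sieve},
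$$|\langle\kcal f',f\rangle|\leq\lambda^{2\ep}r\sqrt{mm'}\leq\lambda^{2\ep}\frac{r}{K\sqrt{r_Qr_{Q'}}}\,mm'\leq\lambda^{2\ep}K^{-1}\Big(\frac{r_+}{r_-}\Big)^{1/2}mm'.$$
Now sum over $j,j',Q,Q'$, integrate in $s,s'$, and use $\mu(B)\leq1$.
\end{proof}

Take $K=\lambda^{1/6+2\ep}$ and $B=\ical\setminus L$. By \eqref{range} and Lemma \ref{heavysum}, every Ehrenfest operator satisfies
\begin{equation}\label{oneclass}
|\langle\kcal\phi_B,\phi_B\rangle|\leq C\lambda^{2\ep}K^{-3/2}\lambda^{1/4}=C\lambda^{-\ep}.
\end{equation}
By Lemma \ref{green} of the Appendix, there is an Ehrenfest operator of level $\lambda$ with $\kcal\phi=\phi$. Since $\phi=\phi_B+\phi_L+O(h^\infty)$, \eqref{parts} and the norm bound of Proposition \ref{sieve} give
$$1=\langle\kcal\phi,\phi\rangle\leq C\lambda^{-\ep}+(\log\lambda)^C\mu(L)^{1/2}.$$
Hence $\mu(L)\geq(\log\lambda)^{-C}$.

Now use $\mu(L)=\langle\phi_L,\phi\rangle$. H\"older's inequality and $\|\phi\|_{L^{4/3}}\leq\|\phi\|_{L^1}^{1/2}\|\phi\|_{L^2}^{1/2}$ give
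\begin{equation}\label{holder}
\mu(L)\leq\|\phi_L\|_{L^4}\|\phi\|_{L^1}^{1/2},\qquad
\mu(L)\leq|E|^{1/4}\|\phi_L\|_{L^4}+\|\phi\|_{L^2(M\setminus E)}.
\end{equation}
By Proposition \ref{light}, $\|\phi_L\|_{L^4}^4\leq C\lambda^{1/6+9\ep}$. The first inequality then gives $\|\phi\|_{L^1}\geq c\lambda^{-1/12-5\ep}$. If $|E|\leq\lambda^{-1/6-10\ep}$, the second gives $\|\phi\|_{L^2(M\setminus E)}\geq(\log\lambda)^{-C}$.\qed

\section{Hyperbolic surfaces: Proof of Theorem \ref{hyp}}\label{proof2}

We rescale the curvature to $-1$. The Ehrenfest time is now the same for all geodesics, so we can use the unitary wave group.

\subsection{A lemma on unitary operators}

\begin{lem}\label{hilbert}
Let $V$ be a unitary operator, let $\phi$ be a unit vector with $V\phi=\phi$, and let $k\geq1$ and $0<\beta<1$. Call a vector $u$ {\em admissible} if $p=\langle u,\phi\rangle$ is real and
$$\|u\|^2\leq p,\qquad|\langle V^nu,u\rangle|\leq\beta\quad(n=k,\,k+1).$$
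\begin{enumerate}
\item[(a)] If $u$ is admissible, then $p\leq\frac12+\beta$.
\item[(b)] If $u_1,u_2$ are admissible and $\|u_1+u_2-\phi\|\leq\beta$, then $\beta\geq c_0k^{-2}$, where $c_0>0$ is absolute.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v=u-p\phi$. Then
\begin{equation}\label{anti}
\|v\|^2\leq p-p^2,\qquad|\langle V^nv,v\rangle+p^2|\leq\beta\quad(n=k,\,k+1).
\end{equation}
It follows that $p^2-\beta\leq\|v\|^2\leq p-p^2$, which gives (a).

In (b) we have $p_1+p_2\geq1-\beta$, so $p_1=\frac12+O(\beta)$ by (a). For $v=u_1-p_1\phi$, \eqref{anti} then gives
$$\|v\|^2=\tfrac14+O(\beta),\qquad\|V^kv+v\|+\|V^{k+1}v+v\|=O(\sqrt\beta).$$
Thus $\|Vv-v\|=\|V^{k+1}v-V^kv\|=O(\sqrt\beta)$, and so $\|V^kv-v\|=O(k\sqrt\beta)$. Comparing with the bound for $V^kv+v$, we get $\|v\|=O(k\sqrt\beta)$. This proves (b).
\end{proof}

\subsection{Completion of the proof}
Let $k=\lceil1/\ep\rceil$ and
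$$V=\exp\Big(i\,\frac{\log\lambda}{k}\,(\Lambda-\lambda)\Big).$$
By Lemma \ref{wave} of the Appendix, $\Pi^*V^n\Pi$ is an Ehrenfest operator for $n=k$ and $n=k+1$. For $B\subset\ical$, put $u_B=\Pi\phi_B$. By \eqref{parts},
\begin{equation}\label{uB}
\langle u_B,\phi\rangle=\mu(B),\qquad\|u_B\|^2\leq\mu(B),\qquad\langle V^nu_B,u_B\rangle=\langle\Pi^*V^n\Pi\phi_B,\phi_B\rangle.
\end{equation}

First take $K=\lambda^{1/10+3\ep}$. By \eqref{range}, we can split $\ical\setminus L=B_1\sqcup B_2$ according as the side of the maximal heavy square lies in
$$[\lambda^{-1/2},\lambda^{-3/10})\qquad\text{or}\qquad[\lambda^{-3/10},\lambda^{-1/10}].$$
In both cases $r_+/r_-=\lambda^{1/5}$. By Lemma \ref{heavysum}, the last quantity in \eqref{uB} is $O(\lambda^{-\ep})$ for $B=B_1$ and $B=B_2$. Also
$$\|u_{B_1}+u_{B_2}-\phi\|\leq\mu(L)^{1/2}+O(h^\infty).$$
Lemma \ref{hilbert}(b) now shows that $\mu(L)\geq c\,k^{-4}$ for large $\lambda$.

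By Proposition \ref{light}, $\|\phi_L\|_{L^4}^4\leq C\lambda^{1/10+10\ep}$. So \eqref{holder} gives $\|\phi\|_{L^1}\geq c\lambda^{-1/20-5\ep}$. It also gives $\|\phi\|_{L^2(M\setminus E)}\geq c$ whenever $|E|\leq\lambda^{-1/10-11\ep}$.

Finally, take $K=\lambda^{1/6+2\ep}$ and $B=\ical\setminus L$. By \eqref{oneclass} and Lemma \ref{hilbert}(a), $\mu(B)\leq\frac12+o(1)$. If $|E|\leq\lambda^{-1/6-10\ep}$, then
$$\|\phi\|_{L^2(E)}\leq\|\phi_B\|_{L^2}+|E|^{1/4}\|\phi_L\|_{L^4}+O(h^\infty)\leq2^{-1/2}+o(1).$$
This completes the proof of Theorem \ref{hyp}.\qed

\section{Appendix}

We recall the Hadamard parametrix on $\tM$; see \cite[\S17.4]{Ho2} and \cite{Be}. Put $\Theta=J/d$. The Hadamard coefficients are $u_j=\Theta^{-1/2}v_j$, where $v_0=1$ and, up to normalizing constants,
$$v_{j+1}(z,w)=\int_0^1t^j\,\big(\Theta^{1/2}\Delta_w\Theta^{-1/2}v_j\big)(z,x(t))\,dt.$$
Here $x(t)$ is the geodesic from $z$ to $w$. By Lemma \ref{jacobi} and \eqref{geodder}, each derivative of each $v_j$ is $O((1+d)^C)$. Thus the $v_j$ are tame on $\{d\leq C\log\lambda\}$.

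\begin{lem}\label{green}
There is an Ehrenfest operator $\kcal$ of level $\lambda$ with $\kcal\phi=\phi$.
\end{lem}

\begin{proof}
Let $F_j(d)=c_j(d/\lambda)^jH_j^{(1)}(\lambda d)$ be the outgoing Euclidean potentials, where $H^{(1)}_j$ is the Hankel function. With the standard constants $c_j$, the kernel $G_n=\sum_{j\leq n}u_jF_j(d)$ satisfies
$$(-\Delta_w-\lambda^2)G_n(z,w)=\delta_z(w)-(\Delta_wu_n)F_n(d).$$
For $n\geq1$ the last term is $O(\lambda^{-n}(1+d)^{C_n})$. For $1\leq d\leq C\log\lambda$, the Hankel asymptotics give
$$G_n=(\lambda J)^{-1/2}e^{i\lambda d}A_n,$$
with $A_n$ tame.

Let $\zeta=\zeta_0(J/\lambda)$, where $\zeta_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By Lemma \ref{jacobi}, $\zeta$ is tame and supported where $d\leq C\log\lambda$. Pair $(-\Delta_w-\lambda^2)(\zeta G_n)$ with the lift of $\phi$. The result is zero, so
$$\phi(z)=\int_{\tM}\Big(2\nabla_w\zeta\cdot\nabla_wG_n+(\Delta_w\zeta)G_n+\zeta(\Delta_wu_n)F_n\Big)\phi(w)\,dw.$$
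The first two terms are supported where $\lambda\leq J\leq2\lambda$, and there they equal $e^{i\lambda d}$ times a tame function. The sum of the third term over $\Gamma$ is $O(\lambda^{-10})$ if $n$ is large.
\end{proof}

\begin{lem}\label{wave}
In curvature $-1$, if $\log\lambda\leq\tau\leq(1+\ep)\log\lambda$, then $\Pi^*e^{i\tau(\Lambda-\lambda)}\Pi$ is an Ehrenfest operator of level $e^\tau$.
\end{lem}

\begin{proof}
For a fixed $\chi\in C_0^\infty(\R)$, the operator equals
$$\int\chi(t-\tau)e^{it(\Lambda-\lambda)}\,dt=2\int\chi(t-\tau)e^{-i\lambda t}\cos(t\Lambda)\,dt+O(h^\infty).$$
The kernel of $\cos(t\Lambda)$ is the sum over $\Gamma$ of the corresponding kernel on $\tM$. For $t>0$ the latter is supported in $d\leq t$ and equals
$$\sum_{j\leq n}c_j'\,u_j(z,w)\,\partial_t(t^2-d^2)_+^{j-1/2}+R_n.$$
Any prescribed number of $t$-derivatives of $R_n$ are $O(e^{Ct})$ if $n$ is large \cite{Be}. In constant curvature the integral in $t$ can be evaluated without a remainder, as follows.

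Put $\Lambda_0=(-\Delta-\frac14)^{1/2}$ and $\lambda_0=(\lambda^2-\frac14)^{1/2}$. Up to a negligible error, our operator is $m(\Lambda_0)$, where
$$m(s)=2\int\chi_\lambda(t-\tau)e^{-i\lambda_0t}\cos(ts)\,dt$$
and $\chi_\lambda$ is bounded in $C_0^\infty$. Indeed, for $|s-\lambda_0|\leq\lambda^{1/2}$ we have $(s^2+\frac14)^{1/2}-\lambda=(s-\lambda_0)(1+O(\lambda^{-2}))$. Taylor expansion to any fixed order replaces $\chi$ by $\chi$ plus a combination of its derivatives with small coefficients, with an error which is as high a power of $h$ as we wish. Elsewhere on the spectrum both multipliers are rapidly decreasing.

By the inversion formula for the Selberg transform \cite[\S1.8]{Iw}, $m(\Lambda_0)$ has kernel $\sum_\gamma k(d(z,\gamma w))$, where
$$k(d)=c\int_d^\infty\frac{\partial_t\big(\chi_\lambda(t-\tau)e^{-i\lambda_0t}\big)}{\sqrt{\cosh t-\cosh d}}\,dt.$$
This vanishes for $d\geq\tau+C$, and it is negligible for $d\leq\tau-C$ by integration by parts. For $|d-\tau|\leq C+1$, put $t=d+v$. Then $\cosh t-\cosh d=e^dv\,q(d,v)$, where $q$ is bounded below and has bounded derivatives. Hence
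$$k(d)=\lambda\,e^{-d/2}e^{-i\lambda_0d}\int_0^\infty e^{-i\lambda_0v}v^{-1/2}a(d,v)\,dv,$$
where $a$ has bounded derivatives and bounded support in $v$. The integral and its $d$-derivatives are $O(\lambda^{-1/2})$.

Since $\lambda^{1/2}e^{-d/2}\leq C$ and $\lambda-\lambda_0=O(h)$, the kernel $k$ is, up to a negligible error, $e^{-i\lambda d}$ times a tame function supported where $J=\sinh d\asymp e^\tau$.
\end{proof}

\end{document}
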